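\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Kloosterman sums of half integral weight]{Uniform bounds beyond the exponent $1/6$ for sums of Kloosterman sums of half integral weight}
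\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be the multiplier of the Dedekind eta function. For all $m>0$ and $n<0$ we prove that
\[
\sum_{c\le x}\frac{S(m,n,c,\chi)}{c}\ll_\ep\big(x^{\frac5{31}}+|mn|^{\frac7{32}}\big)|mnx|^\ep .
\]
This lowers both exponents in the bounds of Ahlgren--Andersen, Dunn and Sun. In particular, Kuznetsov's exponent $1/6$ is improved with no loss of uniformity. For $x\ge|mn|^{16/5}$ a second method, based on the pair correlation of roots of quadratic congruences, gives the bound $x^{5/32+\ep}$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Write $e(x):=\exp(2\pi ix)$ and let $S(m,n,c)$ be the classical Kloosterman sum. Its analogue for the weight $1/2$ multiplier $\chi$ of the Dedekind eta function is
\[
S(m,n,c,\chi):=\sum_{\substack{0\le a,d<c\\ \gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in \mathrm{SL}_2(\Z)}}\overline\chi(\gamma)\,e\Big(\frac{\tilde ma+\tilde nd}{c}\Big),\qquad \tilde n:=n-\frac{23}{24}.
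\]
Our subject is the sum
\[
\cS(m,n;x):=\sum_{c\le x}\frac{S(m,n,c,\chi)}{c},\qquad m>0>n .
\]
The case $m=1$ governs the convergence of Rademacher's series for the partition function. Estimating each term separately gives $x^{1/2}|mnx|^\ep$, while the analogue of the Linnik--Selberg conjecture predicts $|mnx|^\ep$.

For the classical sums Kuznetsov \cite{Ku} obtained the exponent $1/6$ in the $x$-aspect, and Sarnak and Tsimerman \cite{ST} made his bound uniform in $m$ and $n$. That exponent still stands; see \cite{Log} for recent work on the accompanying logarithm. For the multiplier $\chi$, Ahlgren and Andersen \cite{AA} proved
\begin{equation}\label{shape}
\cS(m,n;x)\ll_\ep\big(x^{\frac16}+|mn|^{\alpha}\big)|mnx|^\ep
\end{equation}
with $\alpha=1/4$. Dunn \cite[Theorem~1.1]{D} showed that
\[
\cS(m,n;x)\ll_\ep\Big(x^{\frac16}+\frac{m^{\frac14}+|n|^{\frac14}}{|mn|^{\frac1{308}}}+|mn|^{\frac{19}{77}}\Big)|mn|^\ep\log^3x
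\]
when neither $5^4$ nor $7^4$ divides $24n-23$. Building on Ahlgren and Dunn \cite{AD}, Sun \cite{Su} obtained \eqref{shape} with $\alpha=143/588$. For $m=1$, Andersen and Wu \cite{AW} reached $\alpha=2/9$ by means of a cubic moment of $L$-functions, as Andersen and Duke \cite{AnD} had done for Kohnen's plus space. Each of these bounds contains the term $x^{1/6}$.

We improve both terms of \eqref{shape} at once.

\begin{theorem}\label{thm1}
For all integers $m>0$, $n<0$ and all $x\ge1$ we have
\[
\sum_{c\le x}\frac{S(m,n,c,\chi)}{c}\ll_\ep\big(x^{\frac5{31}}+|mn|^{\frac7{32}}\big)|mnx|^\ep .
\]
\end{theorem}

When $x$ is large compared with $|mn|$, a different argument gives more.

\begin{theorem}\label{thm2}
For all integers $m>0$, $n<0$ and all $x\ge|mn|^{16/5}$ we have
\[
\sum_{c\le x}\frac{S(m,n,c,\chi)}{c}\ll_\ep x^{\frac5{32}+\ep}.
\]
\end{theorem}

\begin{remark}
Both theorems are unconditional, and both fall well short of the conjecture. We have not obtained the exponent $5/32$ with the uniformity of Theorem~\ref{thm1}. The proof of Theorem~\ref{thm2} replaces certain ellipses by pairs of lines, and this needs $|mn|$ to be small. Neither argument applies to the classical sums $S(m,n,c)$.
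\end{remark}

The exponent $1/6$ arises as follows. If the cutoff is smoothed over a length $x/T$, then the trace formula gives $T^{1/2}$, and the smoothing costs $x^{1/2}/T$ when estimated trivially. We find cancellation in the second quantity. This is possible because $S(m,n,c,\chi)$ is a sum over roots of a quadratic congruence, as we recall in Section~\ref{pre}.

Sections~\ref{level} and~\ref{maass} treat the smoothed sum. There we combine Iwaniec's averaging over the level \cite{Iw}, first applied to Maass forms by Duke \cite{Du}, with the estimates of Deshouillers and Iwaniec \cite{DI}.

Theorem~\ref{thm1} is proved in Section~\ref{sec1}. Following Hooley \cite{Ho}, we approximate the roots by fractions $\overline u/s$. We take $s$ much smaller than $\sqrt x$, so that many short Kloosterman sums share a modulus, and we apply the moment method of Burgess \cite{Bu}.

Theorem~\ref{thm2} is proved in Sections~\ref{bil} and~\ref{sec2}. We bound a Weyl sum by the pair correlation of the roots. Sorting the pairs into orbits (compare Marklof and Welsh \cite{MW}) and applying Poisson summation leads to a bilinear form whose phase is the slope of the line through two points. We estimate this form by a fourth moment, in the spirit of Bombieri--Iwaniec \cite{BI} and Dyatlov--Zahl \cite{DZ}.

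\section{Preliminaries}\label{pre}

We write $A\lesssim B$ for $A\ll_\ep X^\ep B$, where $X$ is the product of the large parameters in the statement at hand. A quantity is \emph{negligible} if it is $O(X^{-j})$ for every $j$. We put $\hat f(\tau):=\int f(y)e(-\tau y)\,dy$, $\Gamma:=\mathrm{SL}_2(\Z)$ and $\Gamma_\infty:=\{\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)\}$.

Let $d\equiv d'\equiv1\pmod{24}$ with $d$ square-free, and let $D:=dd'$. For an integral binary quadratic form $Q=[a,b,*]$ of discriminant $D$ with $a>0$, put
\[
\theta=\theta_Q:=\frac b{2a},\qquad \omega(Q):=\mathbf 1_{6\mid a}\Big(\frac{12}b\Big)\chi_d(Q),
\]
where $\chi_d$ is the genus character. Define the Weyl sums
\[
W_h(a):=\sum_{\substack{b\bmod 2a\\ b^2\equiv D\ (4a)}}\omega([a,b,*])\,e\Big(\frac{hb}{2a}\Big).
\]
If $24m-23=dw^2$ and $24n-23=d'$, with any signs, then Andersen's identity \cite[Theorem~3]{An} (see also \cite[Section~3]{AW}) states that
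\begin{equation}\label{salie}
\frac{S(m,n,c,\chi)}{\sqrt c}=\kappa\Big(\frac{12}w\Big)\sum_{u\mid(w,c)}\mu(u)\Big(\frac du\Big)W_{w/u}\Big(\frac{6c}u\Big)
\end{equation}
for an absolute constant $\kappa$.

Let $\varrho(a)$ be the number of terms in $W_h(a)$. If $f$ is the largest integer with $f^2\mid(a,D)$, then $f$ divides each root $b$ and $\varrho(a)\lesssim f$. Hence
\begin{equation}\label{roots}
\sum_{x\le a\le x+H}\varrho(a)\lesssim H+\sqrt x\qquad(0<H\le x).
\end{equation}

For $v\in\Z^2$ put $\omega(Q,v):=\omega(Q\circ\gamma)$ if $v$ is congruent modulo $12$ to the first column of some $\gamma\in\Gamma$, and $\omega(Q,v):=0$ otherwise. This is well defined, since $\chi_d$ is a class invariant and another choice of $\gamma$ replaces $(a,b)$ by some $(a,b+2aj)$ modulo $12$.

Now let $D<0$, and let $\cQ$ be the set of positive definite forms of discriminant $D$. A pair $Q,Q'\in\cQ$ has the invariant
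\begin{equation}\label{inv}
t:=\disc(Q-Q')=4aa'(\theta-\theta')^2+|D|\frac{(a-a')^2}{aa'} .
\end{equation}
If $Q\ne Q'$, simultaneous diagonalisation gives real linear forms $\alpha,\alpha'$, each unique up to sign, and a number $0<\lambda<1$ such that
\begin{equation}\label{normal}
Q=\alpha^2+\lambda\alpha'^2,\qquad Q'=\lambda\alpha^2+\alpha'^2,\qquad |D|=4\lambda J^2,\qquad \sqrt t=2J(1-\lambda),
\end{equation}
where $J:=|\det(\alpha,\alpha')|$. In particular $J\asymp\sqrt t+\sqrt{|D|}$.

The group $\Gamma$ acts on triples by $(Q,Q',v)\mapsto(Q\circ\gamma,Q'\circ\gamma,\gamma^{-1}v)$. Moving $v$ to $(1,0)$ identifies the orbits having $v$ primitive with the $\Gamma_\infty$-orbits of pairs.

\begin{lemma}\label{pairs}
Consider the orbits of triples $(Q,Q',v)$ with $v\in\Z^2\setminus\{0\}$ and $0<t\le N^2$.
\begin{enumerate}
\item[(a)] The number with $v$ primitive, $Q(v)\asymp Q'(v)\asymp C$ and $Q(v)-Q'(v)\ll\rho C$ is $\lesssim N^2+\rho CN$.
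\item[(b)] If $H\le x/2$, the number with $Q(v),Q'(v)\in[x-H,x+H]$ is
\[
\lesssim N^2+H^2N/x+H\big(N+\sqrt{|D|}\big)(N/x)^{\frac12}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A pair with invariant $t>0$ is a representation of the non-degenerate form $[D,2D-t,D]$ by the ternary form $\disc$. By the estimate underlying Linnik's basic lemma \cite[Proposition~3.4]{ELMV}, such pairs form $\lesssim f$ orbits, where $f^2$ is the largest square dividing $(D,t)$. So there are $\lesssim\tau$ orbits of pairs with $0<t\le\tau$. For each of them we count the vectors $v$ in the coordinates $(\alpha,\alpha')$, in which $\Z^2$ has covolume $J$.

In (a) we have $\alpha^2+\alpha'^2\asymp C$ and $\alpha^2-\alpha'^2\ll\rho CJ/\sqrt t$. Thus $v$ lies in one of two rectangles centred at $0$ of area $O(\rho CJ/\sqrt t)$. These contain $O(1+\rho C/\sqrt t)$ primitive vectors, and (a) follows.

In (b), $v$ lies in one of four annular sectors of width $O(H/\sqrt x)$ and diameter $O(HJ/\sqrt{xt})$. The shortest lattice vector has length $\asymp\sqrt{A_0}$, where $A_0$ is the minimum of $Q+Q'$. Each sector is a difference of two convex sets of comparable diameter, so the number of $v$ is
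\[
\ll1+\frac{H^2}{x\sqrt t}+\frac{HJ}{\sqrt{xtA_0}}.
\]
An orbit with $t\le\tau$ and $A_0\le A$ contains a pair with $a,a'\le A$. By \eqref{inv} and \eqref{roots}, the number of such orbits is
\[
\ll\sum_{a,a'\le A}\varrho(a)\varrho(a')\Big(1+\sqrt{\frac{\tau}{aa'}}\Big)\lesssim A^2+A\sqrt\tau .
\]
It is also $\lesssim\tau$, and hence $\lesssim A^{1/2}\tau^{3/4}$. Dyadic summation gives $\sum(tA_0)^{-1/2}\lesssim N^{1/2}$, and (b) follows.
\end{proof}

\section{Averaging over the level}\label{level}

We need the following consequence of the Kuznetsov formula and the large sieve of \cite{DI}. It is contained in \cite[Lemma~2.5]{DRZ}, where this formulation is credited to Topacogullari and Pascadi.

\begin{lemma}\label{DIlem}
Let $m,r,s\ge1$ with $(r,s)=1$, and let $(\gamma_h)$ be supported on $H<h\le2H$. Let $V$ be smooth with bounded derivatives and supported in a fixed compact subset of $(0,\infty)^2$. For $\mathcal C$ larger than a suitable constant and $\Xi:=\sqrt{mH}/\mathcal C$ we have
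\begin{multline*}
\sum_h\gamma_h\sum_{(c,r)=1}V\Big(\frac hH,\frac{sc\sqrt r}{\mathcal C}\Big)S(m\overline r,\pm h,sc)\\
\lesssim\big(1+\Xi^{-\frac12}\big)\frac{\mathcal C\|\gamma\|_2}{1+\Xi}\Big(1+\Xi^2+\frac{\sqrt{(rs,m)m}}{rs}\Big)^{\frac12}\Big(1+\Xi^2+\frac H{rs}\Big)^{\frac12}.
\end{multline*}
\end{lemma}

In this section $d'=d$, and $q:=|d|$ is large. Let $P:=q^{1/8}$, and let $\cP$ be the set of primes in $(P,2P]$ that do not divide $6q$.

\begin{prop}\label{iwaniec}
For $C\ge1/2$ and every interval $I\subset(C,2C]$ we have
\[
\sum_{p\in\cP}\ \sum_{c\in I,\ p\mid c}W_1(6c)\,e\Big({\pm}\frac q{12c}\Big)\lesssim Cq^{-\frac1{16}}+C^{\frac12}q^{\frac38}.
\]
\end{prop}

\begin{proof}
By \eqref{roots} we may assume that $C\ge q^{3/4}$. Put
\[
Y:=\min(P,Cq^{-\frac34}),\qquad T:=(1+q/C)^{\frac12}\ll q^{\frac18}.
\]
We must prove the bound $CY^{-1/2}$.

\emph{Reduction to Kloosterman fractions.} Write $c=c_0c_1$ with $c_0\mid(6q)^\infty$ and $(c_1,6q)=1$. There are $\lesssim1$ values of $c_0$, so we fix one and put $r:=6c_0$. A root $b$ of $b^2\equiv q^2\pmod{24c}$ is determined by its class $b_0$ modulo $2r$ and a coprime factorisation $c_1=kl$, where $b\equiv\pm q\pmod k$ and $b\equiv\mp q\pmod l$.

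Let $d_0\equiv1\pmod 4$ satisfy $|d_0|=(c,q)$. Then $\chi_d([6c,b,c'])=\big(\frac{d/d_0}{6c}\big)\big(\frac{d_0}{c'}\big)$ by \cite[Section~3]{An}. Since $d_0\mid b$, the class of $c_1c'=(b^2-q^2)/4r$ modulo $d_0$ depends only on $b_0$. Therefore
\[
W_1(6c)e\Big({\pm}\frac q{12c}\Big)=\Big(\frac d{c_1}\Big)E(\overline{c_1})\sum_{\substack{kl=c_1\\(k,l)=1}}e\Big({\pm}\frac{q\,\overline{rl}}k\Big),\qquad E(y):=\sum_{b_0}\epsilon(b_0)e\Big(\frac{(b_0\pm q)y}{2r}\Big),
\]
with $|\epsilon(b_0)|\le1$. Let $f^2$ be the largest square dividing $(r,q^2)$. Then $E$ has $\lesssim f\le\sqrt r$ terms, mean square $\lesssim f$ and period $2r/f$. The first fact settles the case $r>Y$. The other two show that $E(\overline{c_1})$ is a combination of Dirichlet characters modulo $2r$ with coefficients of $\ell^1$-norm $\lesssim\sqrt r$.

Put $Y_1:=Y/r\ge1$. It now suffices to prove that
\begin{equation}\label{tri}
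\cT:=\sum_{p\in\cP}\ \sum_{\substack{c_0kl\in I,\ p\mid kl\\ (k,l)=1}}\psi(kl)\,e\Big({\pm}\frac{q\,\overline{rl}}k\Big)\lesssim\frac Cr\,Y_1^{-\frac12},
\end{equation}
where $\psi$ is $\big(\frac d\cdot\big)$ times a character modulo $2r$. Every such $\psi$ is non-principal, because $q>2r$. Rename the variables so that $(k,l)=(pc,a)$ or $(k,l)=(c,pa)$. We restrict to one of these cases and to dyadic ranges $a\asymp A$, $c\asymp B$. Then $k\asymp K$ and $l\asymp L$, where $KL\asymp PAB\asymp C/r$.

\emph{One short variable.} Suppose that $K\le Y_1$. Fix $p$ and $k$, and complete the sum over $a$ modulo $2rqk$. The zero frequency vanishes, and the bounds for Gauss and Kloosterman sums give $\cT\lesssim PK^{3/2}(rq)^{1/2}$.

Suppose that $L\le Y_1/T^2$. We use
\[
\frac{\overline{rl}}k\equiv-\frac{\overline{rk}}l-\frac{\overline{kl}}r+\frac1{rkl}\pmod1
\]
and complete the sum over $c$ instead. Expanding the second term in characters modulo $r$ costs $\sqrt r$, and removing the third by partial summation costs $T^2$. Thus $\cT\lesssim PL^{3/2}rq^{1/2}T^2$.

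In both cases $\cT\lesssim PY_1^{3/2}rq^{1/2}$. This implies \eqref{tri}, since $PY^2q^{1/2}\le C$.

\emph{The remaining ranges.} Now let $K>Y_1$ and $L>Y_1/T^2$. Remove the condition $c_0kl\in I$ by Perron's formula. Then apply Cauchy--Schwarz with $a,c$ outside, using a smooth majorant $g$ supported in $(0,\infty)$. The diagonal $p=p'$ is acceptable because $P\ge Y_1$. The other terms are
\[
\cO:=\sum_{(r_1a,\,sc)=1}g\Big(\frac aA\Big)g\Big(\frac cB\Big)e\Big(\frac{q\delta\,\overline{r_1a}}{sc}\Big),\qquad\delta:=|p-p'|\in[1,P],
\]
and their conjugates. Here $(r_1,s)=(r,pp')$ if $p\mid k$, and $(r_1,s)=(rpp',1)$ if $p\mid l$. It suffices to bound $\cO/AB$ by a function of $\delta$ whose average over $1\le\delta\le P$ is $\lesssim1/Y_1$. Put $\Delta:=q\delta/CP\asymp q\delta/(r_1sAB)$, so that $\Delta\le T^2$.

First suppose that $K\ge LT^2$. By reciprocity the exponential equals
\[
e\Big({-}\frac{q\delta\,\overline{sc}}{r_1a}\Big)e\Big(\frac{q\delta}{r_1asc}\Big).
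\]
Apply Poisson summation to $c$ modulo $r_1a$. For frequencies $j\ne0$ the integral is $O((1+\Delta)^{-1/2})$ by the second derivative test, and is negligible unless $|j|\lesssim(1+\Delta)r_1A/B$. For $j=0$ it is $O((1+\Delta)^{-1})$, and the Ramanujan sum is at most $r\cdot(q\delta,a)$. Weil's bound gives
\[
\frac{\cO}{AB}\lesssim\frac1{L(1+\Delta)}+\frac{T(r_1A)^{\frac12}}B .
\]
The first term has average $\lesssim1/LT^2\le1/Y_1$. The second is
\[
\ll PT(rL)^{\frac12}/K\ll r^{\frac34}P(T^2C)^{-\frac14}\le r/P\le1/Y_1 .
\]

Finally suppose that $K\le LT^2$. Poisson summation in $a$ gives
\[
\cO=\sum_{(c,r_1)=1}g\Big(\frac cB\Big)\frac A{sc}\sum_j\hat g\Big(\frac{jA}{sc}\Big)S(q\delta\overline{r_1},j,sc).
\]
The term $j=0$ is $\lesssim A/s\ll AB/K$, which is acceptable. We split the rest into ranges $|j|\asymp J\lesssim J_0$, where $J_0:=sB/A\asymp PK/L\ll PT^2$. Write $\delta=\delta_0\delta_1$ with $\delta_0\mid(6q)^\infty$ and $(\delta_1,6q)=1$. Selberg's identity gives
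\[
S(q\delta\overline{r_1},j,sc)=\sum_{u\mid(\delta_1,j,c)}u\,S\big(q\delta_0\overline{r_1},\,\delta_1j/u^2,\,sc/u\big).
\]
For each $u$ we apply Lemma~\ref{DIlem} with $m=q\delta_0$, $H\asymp\delta_1J/u^2$ and $\mathcal C=sB\sqrt{r_1}/u$. Then
\[
\|\gamma\|_2\ll J^{\frac12},\qquad \Xi^2\asymp\frac{\Delta J}{J_0},\qquad \frac H{r_1s}\ll T^2\,\frac\delta P\,\frac J{J_0}\lesssim1+\Xi^2 .
\]
Since $PT\ll q^{1/4}$, the contribution to $\cO$ is
\[
\lesssim A(r_1J)^{\frac12}\big(1+\Xi^{-\frac12}\big)\Big(T+\frac{(rq\delta_0)^{\frac14}}{(r_1s)^{\frac12}}\Big)\lesssim(rAB)^{\frac12}(q\delta_0)^{\frac14}\big(1+\Delta^{-\frac14}\big).
\]
Dividing by $AB$ and averaging over $\delta$, we obtain $\lesssim r(P/C)^{1/2}(q+C)^{1/4}\ll r/Y$. This proves \eqref{tri}.
\end{proof}

\section{Coefficients of Maass cusp forms and smoothed sums}\label{maass}

Let $\{u_j\}_{j\ge0}$ be an orthonormal Hecke basis of Maass cusp forms of weight $1/2$ and multiplier $\chi$ on $\Gamma$, with
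\[
u_j(x+iy)=\sum_{n\in\Z}\rho_j(n)W_{\frac{\sgn\tilde n}4,ir_j}(4\pi|\tilde n|y)e(\tilde nx).
\]
The form $u_0$ is a multiple of $y^{1/4}\eta$, so $\rho_0(n)=0$ for $n\le0$. All other forms have $r_j>1$ \cite[Corollary~5.3]{AA}. For $R\ge1$ put
\[
M_n(R):=|\tilde n|\sum_{R\le r_j\le2R}r_j^{\frac{\sgn\tilde n}2}\frac{|\rho_j(n)|^2}{\cosh\pi r_j}.
\]

\begin{prop}\label{mean}
With $q:=|24n-23|$ we have $M_n(R)\lesssim R^2+q^{\frac38}R+q^{\frac7{16}}$.
\end{prop}

\begin{proof}
We use two known estimates. The first is $M_n(R)\lesssim R^2+q^{1/2}$ \cite[Theorem~4.1]{AnD}. For the second, write $24n-23=(24n_0-23)w^2$ with $24n_0-23$ square-free. The Shimura lift and the Kim--Sarnak bound give $M_n(R)\lesssim w^{1/2}M_{n_0}(R)$; see \cite[Section~8]{D} and \cite[Section~2]{AW}. Since $\min(q^{1/4}R^2,q^{1/2})\le q^{3/8}R$, we may assume that $q$ is square-free and large, and that $R\le q^{1/4}$.

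Let $k:=\frac12\sgn\tilde n$ and $y_c:=\pi q/6c$. Let $S_c$ be $S(n,n,c,\chi)$ if $k>0$, and its conjugate if $k<0$. For $p\in\cP$ the forms $(p+1)^{-1/2}u_j$ are orthonormal on $\Gamma_0(p)$. We apply Proskurin's formula \cite[Lemma~3]{P} on this group in weight $k$, conjugating the forms if $k<0$ (see \cite[Section~3]{AA} and \cite[Section~4]{AnD}). Its spectral terms are non-negative, so for real $t\neq0$
\begin{multline*}
\frac{|\tilde n|}{(p+1)|\Gamma(1-\frac k2+it)|^2}\sum_{j\ge1}\frac{|\rho_j(n)|^2}{\cosh2\pi r_j+\cosh2\pi t}\\
\le\kappa_1+\kappa_2\sum_{p\mid c}\frac{S_c}c\,y_c\int_{-i}^iK_{2it}(y_c\zeta)\zeta^{k-1}d\zeta .
\end{multline*}
Here $\kappa_1,\kappa_2$ depend only on $k$, and the path is the right half of the unit circle.

Integrate against $(t/R)^2e^{-(t/R)^2}$, using $K_{2it}(z)=\int_0^\infty e^{-z\cosh\xi}\cos(2t\xi)\,d\xi$, and sum over $p$. By Stirling's formula we obtain
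\begin{equation}\label{Mbd}
M_n(R)\lesssim PR^2+R\,\Big|\sum_{p\in\cP}\sum_{p\mid c}\frac{S_c}c\Phi(y_c)\Big|,
\end{equation}
where
\[
\Phi(y):=y\int_0^\infty\!\!\int_{-i}^ie^{-y\zeta\cosh\xi}\zeta^{k-1}d\zeta\ R\,b(R\xi)\,d\xi,\qquad b(\xi):=(1-2\xi^2)e^{-\xi^2}.
\]
Note that $\int_0^\infty b=0$. For $y\ll1$ this gives $\Phi(y),y\Phi'(y)\ll y/R^2$.

For $y\gg1$, move the path to the horizontal rays from $\pm i$. Then $\Phi(y)=\sum_\pm e^{\pm iy}w_\pm(y)$, where
\begin{align*}
w_\pm(y)&:=\int_0^\infty e^{\pm iy(\cosh\xi-1)}\frac{j_\pm(y\cosh\xi)}{\cosh\xi}R\,b(R\xi)\,d\xi,\\
j_\pm(y)&:=\pm\int_0^\infty e^{-v}(v/y\mp i)^{k-1}dv .
\end{align*}
Both $j_\pm$ and $yj_\pm'$ are bounded. On the exponential, $y\partial_y$ acts as $\tanh(\xi/2)\partial_\xi$, so an integration by parts gives $w_\pm,yw_\pm'\ll1$. For $y\le R^2$, subtracting the value at $\xi=0$ of the factor in front of $Rb(R\xi)$ gives $w_\pm,yw_\pm'\ll y/R^2$.

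Thus for $C<c\le2C$ the function $\Phi(y_c)$ is a sum of two terms $e(\pm q/12c)$ with weights of size and variation $O(\min(1,q/CR^2))$. By \eqref{salie} and Proposition~\ref{iwaniec}, the last term of \eqref{Mbd} is
\[
\lesssim R\sum_{C\text{ dyadic}}C^\ep\min\Big(1,\frac q{CR^2}\Big)\big(C^{\frac12}q^{-\frac1{16}}+q^{\frac38}\big)\lesssim q^{\frac7{16}}+q^{\frac38}R .
\]
Finally, $PR^2\le q^{3/8}R$.
\end{proof}

\begin{prop}\label{smooth}
Let $m>0>n$ and $x,T\ge1$. Let $g$ be smooth and supported in $[\frac12,2]$, with $\int|g'|\ll1$ and $\int|g''|\ll T$. Then
\[
\sum_c\frac{S(m,n,c,\chi)}c\,g\Big(\frac cx\Big)\lesssim T^{\frac12}+|mn|^{\frac7{32}}.
\]
\end{prop}

\begin{proof}
By \eqref{salie} and \eqref{roots} we may assume that $x\ge|mn|^{7/16}$. Put $Y:=4\pi|\tilde m\tilde n|^{1/2}/x\ll|mn|^{1/16}$ and $\phi(y):=g(Y/y)$. By \cite[Theorem~4.1]{AA} the sum equals
\[
8\sqrt i\,|\tilde m\tilde n|^{\frac12}\sum_{j\ge1}\frac{\overline{\rho_j(m)}\rho_j(n)}{\cosh\pi r_j}\check\phi(r_j),\qquad \check\phi(r):=\int_0^\infty k_r(y)\phi(y)\frac{dy}y,
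\]
where $k_r(y):=\cosh(\pi r)K_{2ir}(y)$.

The Mellin transform of $k_r$ is $2^{s-2}\cosh(\pi r)\Gamma(\frac s2+ir)\Gamma(\frac s2-ir)$. On the line $\operatorname{Re}s=\ep$ we have $\int\phi(y)y^{-s-1}dy\lesssim1/|s|$. Parseval's and Stirling's formulas therefore give $\check\phi(r)\lesssim1/r$.

Put $\mathcal D:=y\,d/dy$, so that $\mathcal D^2k_r=-(4r^2-y^2)k_r$. The function $(4r^2-y^2)k_r^2+(\mathcal Dk_r)^2$ is decreasing, and its limit at $0$ is $\asymp r$. So $k_r\ll r^{-1/2}$ and $\mathcal Dk_r\ll r^{1/2}$ for $y\le r$. Inserting the differential equation and integrating by parts once or twice, we get
\[
\check\phi(r)\ll r^{-\frac32}\min(1,T/r)\qquad(r\ge2Y).
\]

By Proposition~\ref{mean},
\[
\big(M_m(R)M_n(R)\big)^{\frac12}\lesssim R^2+R^{\frac32}|mn|^{\frac3{16}}+R|mn|^{\frac7{32}} .
\]
By Cauchy--Schwarz, the dyadic ranges $R\le2Y$ contribute $\lesssim Y+Y^{1/2}|mn|^{3/16}+|mn|^{7/32}\ll|mn|^{7/32}$. The ranges $R>2Y$ contribute $\lesssim T^{1/2}+|mn|^{7/32}$.
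\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec1}

\begin{prop}\label{short}
Let $D<0$ and $h,x,T\ge1$, with $x\le T^{31/10}$ and $h^2|D|\le T^{7/3}$. For every interval $I\subset[x,x+x/T]$ we have
\[
\sum_{a\in I}W_h(a)\lesssim(xT)^{\frac12}.
\]
\end{prop}

To deduce Theorem~\ref{thm1}, put $\mathcal N:=|(24m-23)(24n-23)|$ and $T:=(6x)^{10/31}+\mathcal N^{7/16}$. Replace the condition $c\le x$ by a smooth weight which decreases from $1$ to $0$ on $[x,x+x/T]$. By a dyadic partition of unity and Proposition~\ref{smooth}, the smoothed sum is $\lesssim T^{1/2}$. To the terms with $c>x$ we apply \eqref{salie}. For each $u\mid w$, Proposition~\ref{short} applies with $h=w/u$ and with $6x/u$ in place of $x$, because $h^2|D|\le\mathcal N$. By partial summation these terms also contribute $\lesssim T^{1/2}$. This gives the theorem.

The proof of Proposition~\ref{short} uses a sixth moment. Let $f_s(u):=e(h\overline u/s)$ if $(u,s)=1$, and $f_s(u):=0$ otherwise. For $K\ge1$ let $\cM(u,s)$ be the maximum of $|\sum_kf_s(u+k)|$, where $k$ runs over the intersection of a subinterval of $[1,2K]$ with a residue class modulo $12$.

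\begin{lemma}\label{sixth}
We have $\sum_{s\le U}\sum_{u\bmod s}\cM(u,s)^6\lesssim U^2K^3+U^{\frac32}K^6$.
\end{lemma}

\begin{proof}
First let $k$ run over a fixed set of at most $L$ integers in $[1,2K]$, and expand the sixth power. There are $O(L^3)$ tuples $(k_1,\dots,k_6)$ in which every value is repeated, and they contribute $O(U^2L^3)$.

For any other tuple, $\Delta:=\prod_{j\ne i}(k_i-k_j)$ is non-zero for some $i$. Write $s=s_1s_2$, where $s_2$ is the square-full part. We use Weil's bound for rational functions at the primes dividing $s_1$ but not $h\Delta$, and the trivial bound elsewhere. The sum over $u$ is then $\lesssim s_2s_1^{1/2}(s_1,h\Delta)^{1/2}$, and its sum over $s\le U$ is $\lesssim U^{3/2}$.

So a fixed set gives $\lesssim U^2L^3+U^{3/2}L^6$. Every interval is a union of $O(\log 2K)$ dyadic ones, and there are $O(K/L)$ dyadic intervals of length $L$. The lemma follows from H\"older's inequality.
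\end{proof}

\begin{proof}[Proof of Proposition~\ref{short}]
Call the sum $\Sigma$. By \eqref{roots} we may assume that $x\ge T^3$ and that $T$ is large. Put
\[
H:=x/T,\qquad K:=\big\lceil\max(T^{\frac16},x^2T^{-6})\big\rceil\ll T^{\frac15},\qquad U:=KT,\qquad\cL:=\log x .
\]
The hypotheses imply that
\begin{equation}\label{ineqs}
h^2|D|\le U^2,\quad H\le U^2,\quad x\le U^3\ll xT,\quad x^2\le HU^{\frac72},\quad|D|U^3K\ll x^2 .
\end{equation}

\emph{A partition of unity.} The following device is a form of the delta method of \cite{DFI}. Let $F(y):=e^{-\pi y^2/2}-2e^{-2\pi y^2}$ and $G(y):=2\sum_{j\ge1}F(jy)$. By Poisson summation, $\sum_{\mathbf w\ne0}F(|\mathbf w|)=1$ for every unimodular lattice in $\R^2$. Since $\int_\R F=0$, Poisson summation also shows that $G$ has bounded variation on $(0,\infty)$. We take the lattice $\{(s/U,U(r-s\theta)):r,s\in\Z\}$ and obtain
\[
1=G(U)+\sum_{s\ge1}\sum_{(r,s)=1}G\Big(\sqrt{s^2/U^2+U^2\ell^2/4a^2}\Big),\qquad\ell:=2ar-bs .
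\]
Insert this into $\Sigma=\sum\omega(Q)e(h\theta)$, where $Q\in\cQ/\Gamma_\infty$ and $a\in I$. With negligible error we may discard $G(U)$ and restrict to $s\le\cL U$ and $|\ell|\le\cL x/U$.

\emph{Change of variables.} Choose $\gamma=\left(\begin{smallmatrix}u&*\\s&r\end{smallmatrix}\right)\in\Gamma$ and write $Q=R\circ\gamma$ with $R=[A,B,*]$. For fixed $s$ this is a bijection between the pairs $(Q,r)$ and the pairs $(R,u)$, both taken modulo $\Gamma_\infty$. We have
\[
a=R(u,s),\qquad\ell=2Au+Bs,\qquad4Aa=\ell^2+|D|s^2,\qquad\theta\equiv\frac{\overline u}s-\frac\ell{2as}\pmod1 .
\]

Fix $s$ and a representative $R$. The conditions $a\in I$ and $|\ell|\le\cL x/U$ confine $u$ to at most two intervals. The factor $\omega(Q)=\omega(R,(u,s))$ has period $12$ in $u$. The factors $G(\cdot)$ and $e(-h\ell/2as)$ have variation $O(\cL)$, since $h\le U$. What remains is $f_s(u)$.

By partial summation, the terms with $u$ in a block $(jK,(j+1)K]$ contribute $\lesssim\cM(u_0,s)$ for every $u_0$ in the preceding block. We average over those $u_0$ which are coprime to $s$. There are $\gtrsim K$ of them, because $K\ge x^{1/20}$.

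If the block contains a term at all, then $AK\ll\cL^2x/U$ by \eqref{ineqs}. Hence $\ell\ll\cL^2x/U$ throughout both blocks. As $\ell=\partial R/\partial u$, we also have $R(u_0,s)-x\ll\cL^2H$. Applying the inverse bijection to $(R,u_0)$, we conclude that
\begin{equation}\label{nuM}
\Sigma\lesssim1+\frac1K\sum_{s\le\cL U}\ \sum_{\substack{u\bmod s\\(u,s)=1}}\nu(u,s)\cM(u,s).
\end{equation}
Here $\nu(u,s)$ counts the $Q\in\cQ$ with $a-x\ll\cL^2H$ and $\theta-\overline u/s\ll\cL^2/sU$, for a fixed representative $\overline u$.

\emph{H\"older's inequality.} Restrict to $s\asymp U_0$. Each $Q$ is counted by $\lesssim1$ fractions with such a denominator, so $\sum\nu\lesssim H$ by \eqref{roots}. By \eqref{inv} and \eqref{ineqs}, two forms counted by the same fraction have
\[
\sqrt t\lesssim\frac x{U_0U}+\frac{\sqrt{|D|}}T\lesssim\frac x{U_0U}.
\]
Lemma~\ref{pairs}(b) and \eqref{ineqs} now give
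\[
\sum\nu^2\lesssim H+\frac{x^2}{(U_0U)^2}+\frac{H^2}{U_0U}+\frac{Hx}{(U_0U)^{\frac32}}+\frac{H\sqrt{|D|}}{(U_0U)^{\frac12}}\lesssim H\Big(\frac U{U_0}\Big)^{\frac32}.
\]
We have $(\sum\nu\cM)^6\le(\sum\nu)^4\sum\nu^2\sum\cM^6$. Hence \eqref{nuM} and Lemma~\ref{sixth} yield
\[
|\Sigma|^6\lesssim H^5\big(U^2K^{-3}+U^{\frac32}\big)\ll H^5T^2/K\le(xT)^3. \qedhere
\]
\end{proof}

\section{A bilinear estimate}\label{bil}

For points $z=(\xi,\eta)$ and $z'=(\xi',\eta')$ of $\R^2$ put
\[
\Phi(z,z'):=\frac{\eta-\eta'}{\xi-\xi'} .
\]
Let $V(z,z')$ be smooth with bounded derivatives, and supported in a fixed compact set on which $\xi\ne\xi'$. Let $T$ be large, let $Z$ be a set of $T^{O(1)}$ points in a fixed box, and let $|\beta(z)|\le1$. We estimate
\[
\cB:=\sum_{z\in Z}|g(z)|,\qquad g(z):=\sum_{z'\in Z}\beta(z')V(z,z')e\big({\pm}T\Phi(z,z')\big).
\]
Let $\mathcal R(\delta,\delta')$ be the number of $(z,z')\in Z^2$ with $|\xi-\xi'|\le\delta$ and $|\eta-\eta'|\le\delta'$.

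\begin{lemma}\label{bilinear}
\emph{(a)} We have $\cB\lesssim T\,\mathcal R(1/T,1/T)$.

\emph{(b)} Suppose that $T\le N\ll T^{6/5}$, and that $\mathcal R(\delta,\delta')\le\cA(N+N^2\delta\delta')$ whenever $0<\delta\le\delta'\le N^{-1/4}$. Then $\cB\lesssim\cA N^{\frac{13}8}T^{\frac14}$.
\end{lemma}

\begin{proof}
Tile the plane by rectangles with sides $l_1,l_2$. Sobolev's inequality on each rectangle, followed by Cauchy--Schwarz, gives
\begin{equation}\label{sob}
\sum_{z\in Z}|G(z)|\ll\Big(\frac{\mathcal R(l_1,l_2)}{l_1l_2}\Big)^{\frac12}\max_{i,j\in\{0,1\}}\big\|(l_1\partial_\xi)^i(l_2\partial_\eta)^jG\big\|_2
\end{equation}
for smooth $G$. For (a), take $G=g$ and $l_1=l_2=1/T$. On the support of $V$ the map $z'\mapsto\nabla_z\Phi(z,z')$ is bi-Lipschitz. So, by integration by parts, only pairs at distance $\lesssim1/T$ contribute to the squares of the norms. This proves (a).

For (b), put $\rho:=N^{-1/4}$ and cut the box into squares $B$ of side $\rho$. Let $g_B$ be the part of $g$ with $z'\in B$. We have $|Z|^2\ll\rho^{-2}\mathcal R(\rho,\rho)\ll\cA N^2$, so
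\begin{equation}\label{cs}
\cB^2\ll\cA^{\frac12}N\rho^{-2}\sum_B\sum_{z\in Z}|g_B(z)|^2 .
\end{equation}
Expand $|g_B|^2=\sum_\delta G_{B,\delta}$, where $\delta$ runs over the numbers $2^{-i}\rho\ge T^{-1/2}$ with $i\ge0$. Here $G_{B,\delta}$ collects the pairs $z_1,z_2\in Z\cap B$ with $\delta/2<|\xi_1-\xi_2|\le\delta$, and the lower bound is omitted for the smallest $\delta$.

For such a pair, $\Phi(z,z_1)-\Phi(z,z_2)$ has all its derivatives $O(\rho)$, and those involving $\partial_\eta$ are $O(\delta)$. We apply \eqref{sob} with $l_1=1/T\rho$ and $l_2=1/T\delta$. The normalised derivatives of $G_{B,\delta}$ are sums of the same shape, with amplitudes having bounded derivatives. Let $G$ denote any one of them. Since $N\ll T^{6/5}$ we have $Nl_1l_2\ll1$, and so
\begin{equation}\label{sob2}
\sum_{z\in Z}|G_{B,\delta}(z)|\ll(\cA NT^2\rho\delta)^{\frac12}\max_G\|G\|_2 .
\end{equation}

Now $\|G\|_2^2$ is a sum over $z_1,\dots,z_4\in Z\cap B$ of integrals $\mathcal I$ with phase $\pm T\Theta$, where
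\[
\Theta(z):=\Phi(z,z_1)-\Phi(z,z_2)-\Phi(z,z_3)+\Phi(z,z_4).
\]
Put $\zeta:=z_1-z_2-z_3+z_4$. By Taylor's formula, $\Theta(z)-\zeta\cdot\nabla_{z'}\Phi(z,z_1)$ and all its derivatives are $O(\rho^2)$. The mixed Hessian of $\Phi$ is non-singular and $T\rho^2\ge1$. Hence $\mathcal I$ is negligible unless $|\zeta|\lesssim\rho^2$.

We claim that also
\begin{equation}\label{Ibd}
\mathcal I\lesssim\big(1+T|\xi_1-\xi_2||\xi_1-\xi_3|\big)^{-1}.
\end{equation}
Indeed, $\Theta$ is linear in $\eta$, with
\[
\partial_\eta\Theta=A(\xi):=A_1-A_2,\qquad A_1:=\frac{\xi_1-\xi_3}{(\xi-\xi_1)(\xi-\xi_3)},\quad A_2:=\frac{\xi_2-\xi_4}{(\xi-\xi_2)(\xi-\xi_4)} .
\]
So only the $\xi$ with $A(\xi)\lesssim1/T$ matter. If $\xi_1-\xi_3$ and $\xi_2-\xi_4$ have opposite signs, then $|A|\gg|\xi_1-\xi_3|$ and \eqref{Ibd} follows. Otherwise we write
\[
(\xi-\xi_3)(\xi-\xi_4)A(\xi)=(\xi_1-\xi_2)\frac{(\xi-\xi_3)(\xi-\xi_4)}{(\xi-\xi_1)(\xi-\xi_2)}-(\xi_3-\xi_4).
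\]
The fraction has logarithmic derivative $-A_1-A_2$. Thus the right side has derivative $\gg|\xi_1-\xi_2||\xi_1-\xi_3|$ in absolute value. This bounds the measure of the relevant $\xi$ and proves \eqref{Ibd}.

Let $\mathcal E_B$ be the number of pairs in $Z\cap B$ whose coordinates differ by at most $\rho^2$. By Cauchy--Schwarz, there are $O(\mathcal E_B)$ pairs whose difference lies in any given square of side $\rho^2$. Fixing $z_1,z_3$ and counting $z_2,z_4$, we obtain
\[
\|G\|_2^2\lesssim\mathcal E_B\mathcal F_B,\qquad\mathcal F_B:=\sum_{z,z'\in Z\cap B}\big(1+T\delta|\xi-\xi'|\big)^{-1}.
\]
For the smallest $\delta$ the same bound follows from $\mathcal I\ll1$ on fixing $z_1,z_2$ instead, since $T\delta^2\ll1$.

By hypothesis $\sum_B\mathcal E_B\ll\cA N$, and
\[
\sum_B\mathcal F_B\lesssim\max_{1/T\delta\le\delta'\le\rho}\frac{\mathcal R(\delta',\rho)}{T\delta\delta'}\ll\frac{\cA N^2\rho}{T\delta}.
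\]
So the sum of \eqref{sob2} over $B$ is $\lesssim\cA^{3/2}N^2T^{1/2}\rho$. By \eqref{cs} we get $\cB^2\lesssim\cA^2N^{13/4}T^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec2}

\begin{prop}\label{osc}
Let $D<0$, $h\ge1$ and $h^2|D|\ll x^{5/16}\ll T\le x^{11/32}$. Let $\psi$ be a fixed Schwartz function with $\hat\psi$ supported in $[1,4]$ or in $[-4,-1]$. Then
\[
\sum_aW_h(a)\,\psi\big(T(\sqrt{a/x}-1)\big)\lesssim x^{\frac{21}{32}}.
\]
\end{prop}

We first deduce Theorem~\ref{thm2}. Let $\Psi(y):=\int_y^\infty\psi_0$, where $\hat\psi_0$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then $\Psi(2y)-\Psi(y)$ is a sum of two functions $\psi$ as in Proposition~\ref{osc}. With $y:=\sqrt{c/x}-1$ and $T_0:=x^{5/16}$ we have
\[
\mathbf 1_{c\le x}=\Psi(T_0y)+\sum_{\substack{T=2^iT_0\le x^{11/32}\\ i\ge0}}\big(\Psi(2Ty)-\Psi(Ty)\big)+O\big((1+x^{\frac{11}{32}}|y|)^{-10}\big).
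\]
The first term contributes $\lesssim x^{5/32}$ to $\cS(m,n;x)$ by Proposition~\ref{smooth}. So does the last, by \eqref{salie} and \eqref{roots}. In the middle terms we use \eqref{salie} and replace $c^{-1/2}$ by $x^{-1/2}$, at a cost $\lesssim1$. For each $u\mid w$ we then apply Proposition~\ref{osc} with $6x/u$ in place of $x$, or \eqref{roots} if $T>(6x/u)^{11/32}$. The result is $\lesssim x^{21/32-1/2}$, as required.

\begin{proof}[Proof of Proposition~\ref{osc}]
Call the sum $\Sigma$. Put $\psi_T(y):=\psi(T(y/\sqrt x-1))$ and
\[
H:=x/T,\qquad N:=x^{\frac{11}{16}}/T,\qquad N_1:=\min(T,\sqrt H).
\]
The hypotheses give
\begin{equation}\label{ineqs2}
T\le N\ll T^{\frac65},\quad N^{\frac{13}8}T^{\frac14}\ll H,\quad|D|\ll N_1,\quad T|D|\ll N_1^2\le H .
\end{equation}

\emph{Step 1: pair correlation.} Fix an even $\phi\in C_c^\infty(\R)$ with $\hat\phi\ge0$, and $\hat\phi\ge1$ on $[-1,1]$. Define
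\[
\cV:=\sum_{f\ge1}\ \sum_{(Q,Q')\in\cQ^2/\Gamma_\infty}b_f(Q)\overline{b_f(Q')}\,\phi\Big(\frac{2x(\theta-\theta')}{f^2N}\Big),\qquad b_f(Q):=\omega(Q,(f,0))\psi_T(f\sqrt a).
\]
By Poisson summation, the term with a given $f$ equals
\[
\frac{f^2N}{2x}\sum_{l\in\Z}\hat\phi\Big(\frac{lf^2N}{2x}\Big)\Big|\sum_{Q\in\cQ/\Gamma_\infty}b_f(Q)e(l\theta)\Big|^2 .
\]
Keeping only $f=1$ and $l=h$, we get $|\Sigma|^2\ll x\cV/N$. As $xH/N=x^{21/16}$, it suffices to show that $\cV\lesssim H$.

We regard $\cV$ as a sum over all orbits of triples $(Q,Q',v)$ with $v\neq0$, represented by $v=(f,0)$. Only terms with $|Q(v)-x|,|Q'(v)-x|\lesssim H$ matter. Those with $Q=Q'$ contribute $\lesssim H$ by \eqref{roots}. By Lemma~\ref{pairs}(b), for $M\gg N_1$ the number with $0<t\ll M^2$ is
\begin{equation}\label{count}
\lesssim M^2+HM/T+HM^{\frac32}x^{-\frac12}.
\end{equation}
This is $\lesssim H$ when $M\asymp N_1$. By \eqref{inv}, the factor involving $\phi$ equals $\phi(\sqrt t/N)+O(x^\ep/T)$, and it vanishes unless $t\ll N^2$. After a smooth dyadic partition in $t$, it remains to bound the part $\cV_M$ with $\sqrt t\asymp M$, where $N_1\ll M\ll N$.

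\emph{Step 2: Poisson summation in $v$.} In \eqref{normal} we now have $J\asymp M$ and $\lambda\ll|D|/M^2\ll1/T$. We replace $\psi_T(\sqrt{Q(v)})\overline{\psi_T(\sqrt{Q'(v)})}$ by
\[
F(v):=\sum_{\alpha,\alpha'}\psi_T(\alpha(v))\overline{\psi_T(\alpha'(v))},
\]
where the sum is over the four choices of signs. We also replace the factor involving $\phi$ by $\phi(\sqrt t/N)$. The total error is $\lesssim1/T+T|D|/M^2$ times \eqref{count}, which is $\lesssim H$ by \eqref{ineqs2}.

For each orbit of pairs, apply Poisson summation to $v$ in residue classes modulo $12$. The dual variable is a linear form $k$ with coefficients in $\frac1{12}\Z$. If $\sqrt x\,k=\tau\alpha-\tau'\alpha'$, then
\begin{equation}\label{Fhat}
\hat F(k)=\frac x{JT^2}\sum_{\alpha,\alpha'}\hat\psi\Big(\frac\tau T\Big)\overline{\hat\psi\Big(\frac{\tau'}T\Big)}e(\tau'-\tau).
\end{equation}
In particular $\hat F(0)=0$. We are left with a sum over orbits of triples $(Q,Q',k)$ with $k\ne0$. Move $k$ to the form $k(v_1,v_2)=jv_2/12$ with $j\ge1$. The sum then runs over $j$ and $(Q,Q')\in\cQ^2/\Gamma_\infty$, with the arithmetic factor
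\[
\frac1{144}\sum_{v\bmod12}\omega(Q,v)\omega(Q',v)e(k(v)).
\]
For each $v$ this separates $Q$ from $Q'$.

Write $\alpha=\alpha_0(v_1+\vartheta v_2)$ and $\alpha'=\alpha_0'(v_1+\vartheta'v_2)$. Then
\[
\tau\alpha_0=\tau'\alpha_0'=\frac{j\sqrt x}{12(\vartheta-\vartheta')} .
\]
At most one choice of signs contributes to \eqref{Fhat}. If one does, then $|\alpha_0|\asymp|\alpha_0'|$, which is equivalent to $a\asymp a'$. In that case \eqref{normal} gives $\alpha_0^2=a(1+O(\lambda))$ and $\theta=\vartheta+O(\lambda|\vartheta-\vartheta'|)$, and likewise for $Q'$. So, up to factors $1+O(\lambda)$,
\begin{equation}\label{approx}
J=\frac{\sqrt t}2=\sqrt{aa'}\,|\theta-\theta'|,\qquad|\tau|\sqrt a=|\tau'|\sqrt{a'}=\frac{j\sqrt x}{12|\theta-\theta'|} .
\end{equation}

Put
\[
K:=T^2M/x,\qquad C:=KM/j^2,\qquad\Pi:=j^2/K=M/C .
\]
The terms that occur have $a\asymp a'\asymp C$ and $|\theta-\theta'|\asymp\Pi$, and have size $O(1/K)$. We write the sum over $\cQ^2/\Gamma_\infty$ as
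\[
\frac1\Pi\int_0^1\sum_{Q:\ \sigma\le\theta<\sigma+\Pi}\ \sum_{Q'}\ (\cdots)\,d\sigma .
\]
Attach to each form the point $z=(\xi,\eta):=\big(12(\theta-\sigma)/\Pi,\sqrt{C/a}\big)$. Let $Z_\sigma$ be the set of these points in a sufficiently large fixed compact box in $\R\times(0,\infty)$.

By \eqref{approx} we may replace $|\tau|$ and $|\tau'|$ by $T\eta/|\xi-\xi'|$ and $T\eta'/|\xi-\xi'|$, and similarly for $J$ and $t$. This changes each term by $O(\lambda T/K)$. For each sign of $\xi-\xi'$, the phase becomes $\pm T\Phi(z,z')$ and the amplitude becomes a function $V$ as in Section~\ref{bil}. Since $K\Pi=j^2$, we obtain
\begin{equation}\label{VM}
\cV_M\lesssim H+\sum_{j\ll\sqrt{KM}}\frac1{j^2}\int_0^1\Big(\cB_\sigma+\frac{T|D|}{M^2}|Z_\sigma|^2\Big)d\sigma,
\end{equation}
where $\cB_\sigma$ is a sum of $O(1)$ quantities $\cB$ formed with $Z=Z_\sigma$.

\emph{Step 3: spacing.} A pair counted by $\mathcal R_\sigma(\delta,\delta')$ has $a-a'\ll\delta'C$. By \eqref{inv} it also has $\sqrt t\ll M\delta+\sqrt{|D|}\,\delta'$. Lemma~\ref{pairs}(a) and \eqref{roots} give
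\begin{equation}\label{spacing}
\int_0^1\mathcal R_\sigma(\delta,\delta')\,d\sigma\lesssim M+M^2\delta\delta'+M\sqrt{|D|}\,\delta'^2+\Pi\big(M^2\delta^2+|D|\delta'^2\big).
\end{equation}
We use this in three ways.

First, $\int|Z_\sigma|^2d\sigma\lesssim M^2$. This follows from \eqref{spacing} if $\Pi\le1$, and from \eqref{roots} if $\Pi\ge1$. Hence the last term in \eqref{VM} contributes $\lesssim T|D|\ll H$.

Second, for $\delta\le\delta'\le N^{-1/4}$ the right side of \eqref{spacing} is $\ll(1+\Pi)(N+N^2\delta\delta')$. It is enough to test the hypothesis of Lemma~\ref{bilinear}(b) at dyadic $\delta,\delta'\ge1/N$. So it holds with a number $\cA_\sigma$ of mean $\lesssim1+\Pi$. By \eqref{ineqs2}, the terms with $j\le K$ contribute
\[
\lesssim\sum_{j\le K}\Big(\frac1{j^2}+\frac1K\Big)N^{\frac{13}8}T^{\frac14}\ll H .
\]

Third, Lemma~\ref{bilinear}(a) and the trivial bound give $\int\cB_\sigma\,d\sigma\lesssim MT+M^2\min(1,\Pi/T)$. The terms with $j>K$ therefore contribute
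\[
\lesssim\frac{MT}K+\frac{M^2}{\sqrt{KT}}=H+x^{\frac12}\Big(\frac MT\Big)^{\frac32}\ll H,
\]
since $M/T\ll x^{1/16}$ and $H\ge x^{21/32}$. Thus $\cV_M\lesssim H$, and the proof is complete.
\end{proof}

\end{document}
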